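\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,stmaryrd,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
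\newtheorem{lem}[prop]{Lemma}

\title[Viscous gravity waves up to breaking]{On large periodic gravity waves in a viscous fluid,\\ up to the threshold of breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct large periodic traveling waves for the two-dimensional free boundary incompressible Navier--Stokes equations on a layer of finite depth, with gravity and without surface tension. The viscosity, the depth, the nonzero wave speed and the smooth profile of the forcing are arbitrary. The state of rest belongs to a connected set of smooth waves along which either the forcing amplitude takes every value, or the horizontal velocity on the free surface approaches the wave speed. The latter is the kinematic criterion for breaking. There is no further alternative, since these two quantities control the height, slope and curvature of the surface and its distance to the bed. For waves driven by an applied pressure that is not constant on any interval, we prove that the threshold of breaking is always approached. The proofs use a form of the equations in which inertia acts as a skew viscosity, a decay estimate for the Airy stress function whose exponent does not depend on the shape of the domain, and a weighted identity for Stokes flow under a graph.
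\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equations of motion and traveling waves}

The subject of this paper is a two-dimensional layer of viscous incompressible fluid of unit density. It lies on a flat horizontal bed and has a free upper surface that carries no surface tension. At time $t$ the fluid fills the region $0<y<\zeta(t,x)$, and its velocity $V$ and pressure $P$ obey
\begin{equation}\label{dynamic}
\begin{cases}
\pd_tV+V\cdot\nabla V-\mu\Delta V+\nabla P=-ge_2+\mathsf F,\quad \dv V=0&\text{for }0<y<\zeta,\\
V=0&\text{for }y=0,\\
(PI-2\mu\D V)N=\mathsf PN,\quad \pd_t\zeta=V\cdot N&\text{for }y=\zeta.
\end{cases}
\end{equation}
Here $\mu>0$ is the viscosity, $g\ge0$ is the acceleration of gravity, $\D V=\frac12(\nabla V+\nabla V^{\mathrm t})$, and $N=(-\pd_x\zeta,1)$. The bulk force $\mathsf F$ and the applied pressure $\mathsf P$ are given.

Viscosity dissipates energy, so on a horizontal bed a traveling wave has to be sustained by the forcing. We fix a speed $c>0$ and profiles $\mathsf f$ and $\phi$, periodic in $x$, and take
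\[
\mathsf F=\kappa\,\mathsf f(x-ct,y),\qquad \mathsf P=P_{\mathrm{ext}}+\kappa\,\phi(x-ct,y),
\]
where $\kappa\ge0$ is the forcing amplitude and $P_{\mathrm{ext}}$ is a constant. Negative speeds follow by reflection. A traveling wave is a solution of \eqref{dynamic} that depends on $x$ and $t$ only through $x-ct$. The basic example has $\mathsf f=0$ and $\phi=\phi(x)$, and models a pattern of air pressure moving over the liquid.

For $\kappa=0$ the fluid is at rest, and for small $\kappa$ small waves are known to exist. Our aim is to follow these waves as they become large, and to find out what stops them.

\subsection{Survey of earlier work}

For inviscid fluids this question has a classical answer. Global bifurcation theory continues small waves until the fluid velocity at some point approaches the velocity of the wave. For irrotational flow this leads to the extreme Stokes wave \cite{Toland,AFT}. For flows with vorticity, Constantin and Strauss \cite{CS} obtained a connected set of waves along which the maximum of the horizontal velocity approaches the wave speed. See \cite{survey} for the history.

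The theory of viscous traveling waves began with Leoni and Tice \cite{LT}, who constructed small solitary waves for small forcing. Small periodic waves were obtained by Koganemaru and Tice \cite{KT}. Both papers allow zero surface tension in two dimensions. Related perturbative results include \cite{STmulti,STslow} and the bores of \cite{STbore}. Some steady flows without surface tension had earlier been constructed by the Nash--Moser method \cite{Bemelmans,AB}.

Large waves were first found in simpler models. For Darcy flow, where small waves are due to Nguyen and Tice \cite{NT}, Nguyen \cite{Nguyen} used degree theory to continue them globally in the presence of surface tension, and Brownfield and Nguyen \cite{BrN} constructed slow waves near large equilibria. Large solutions of the viscous shallow water equations appear in \cite{STshallow}. The starting point of the present paper is the work of Nguyen and Stevenson \cite{NS}, who removed surface tension from the global theory for two-dimensional Darcy flow. Under a sign condition on the forcing, they obtained a connected set of waves along which the amplitude, a norm of the surface, or its distortion is unbounded.

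For the Navier--Stokes equations we know of two constructions of large waves. Banihashemi and Nguyen \cite{BaN} perturbed large equilibria to obtain slow periodic waves. Their proof needs surface tension, and they leave open the existence of large periodic waves without it. Abraham and Wheeler \cite{AW} obtained a global curve of periodic roll waves on an incline. Those waves bifurcate from a shear flow, are driven by gravity alone, and are allowed to overturn.

We settle the question of \cite{BaN} in two dimensions, at every nonzero speed, and we identify how the family of waves ends. To our knowledge, no earlier result reduces the breakdown of a global family of Navier--Stokes waves to one pointwise condition on the velocity, or proves that the family must approach it.

\subsection{Nondimensional and stream function reformulations}\label{sec:reform}

We take the period as the unit of length and write $\T=\R/\Z$. The profiles $\mathsf f$ and $\phi$ are assumed smooth on $\T\times[0,\infty)$, with all derivatives bounded. We fix the mean depth $h>0$. For a positive function $\eta$ on $\T$ we put
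\[
\Omega=\{(x,y)\in\T\times\R:0<y<\eta(x)\},\qquad \Sigma=\{y=\eta(x)\},\qquad \Sigma_0=\{y=0\},\qquad N=(-\eta',1).
\]
Let $\eta$ and $v$ be the profiles of $\zeta$ and $V$, and let $p$ be the profile of $P-\mathsf P$. With
\[
T(v,p)=-pI+2\mu\D v,\qquad F_\kappa=\kappa(\mathsf f-\nabla\phi)-ge_2,
\]
the equations for a traveling wave are
\begin{equation}\label{TW}
\begin{cases}
(v-ce_1)\cdot\nabla v-\dv T(v,p)=F_\kappa,\quad\dv v=0&\text{in }\Omega,\\
v=0&\text{on }\Sigma_0,\\
T(v,p)N=0,\quad (c-v_1)\eta'+v_2=0&\text{on }\Sigma,\\
\int_\T\eta=h.
\end{cases}
\end{equation}
A \emph{wave} is a solution $(\kappa,\eta,v,p)$ of \eqref{TW} with $\kappa\ge0$, $0<\eta\in C^{2,1/2}(\T)$, $v\in C^{2,1/2}(\overline\Omega)$ and $p\in C^{1,1/2}(\overline\Omega)$. The \emph{state of rest} is $(0,h,0,g(h-y))$.

Every wave has a stream function $\psi$ on $\overline\Omega$, determined by
\[
v-ce_1=\nabla^\perp\psi=(-\psi_y,\psi_x),\qquad\psi=0\text{ on }\Sigma.
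\]
On the bed $\psi_y=c$ and $\psi=-Q$, where the flux $Q=\int_0^{\eta(x)}(c-v_1)\,dy$ does not depend on $x$.

We encode rates of strain by complex numbers. For a symmetric matrix $A$ let $A^\sharp=\frac12(A_{22}-A_{11})+iA_{12}$. If $B$ is symmetric and trace free, then $A:B=2\re(A^\sharp\overline{B^\sharp})$. For a real function $\Psi$ define
\[
\cD\Psi=\Psi_{xy}+\tfrac i2(\Psi_{xx}-\Psi_{yy}),\qquad
\cof\nabla^2\Psi=\begin{pmatrix}\Psi_{yy}&-\Psi_{xy}\\-\Psi_{xy}&\Psi_{xx}\end{pmatrix}.
\]
The matrix $\cof\nabla^2\Psi$ is divergence free, and
\begin{equation}\label{sharp}
(\D\nabla^\perp\Psi)^\sharp=\cD\Psi,\qquad(\cof\nabla^2\Psi)^\sharp=-i\cD\Psi.
\end{equation}
Since $\nabla^\perp\psi\otimes\nabla^\perp\psi=\cof\nabla^2(\psi^2/2)-\psi\cof\nabla^2\psi$, the convective term in \eqref{TW} equals $-\dv(\psi\cof\nabla^2\psi)$. Hence the symmetric tensor $\widetilde T=T(v,p)+\psi\cof\nabla^2\psi$ satisfies
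\begin{equation}\label{odd}
-\dv\widetilde T=F_\kappa\text{ in }\Omega,\qquad\widetilde TN=0\text{ on }\Sigma,\qquad\widetilde T^\sharp=(2\mu-i\psi)\cD\psi.
\end{equation}
Thus inertia acts as a skew viscosity (an odd viscosity, in the language of \cite{Avron}) proportional to $\psi$. Pairing \eqref{odd} with $\nabla^\perp\Psi$ gives
\begin{equation}\label{weak}
2\re\int_\Omega(2\mu-i\psi)\,\cD\psi\,\overline{\cD\Psi}=\int_\Omega F_\kappa\cdot\nabla^\perp\Psi
\qquad\text{for all }\Psi\in H^2(\Omega)\text{ with }\nabla\Psi=0\text{ on }\Sigma_0.
\end{equation}

\subsection{Main results and discussion}

The \emph{margin} of a wave is
\[
\M=c-\max_\Sigma v_1,
\]
and we call the wave \emph{unbroken} if $\M>0$. This says that no particle on the surface keeps up with the wave. Its failure is the classical kinematic criterion for breaking. The surface is a streamline of $v-ce_1$, so while $\M>0$ it has neither a stagnation point nor a vertical tangent. In particular nothing is lost by working with graphs.

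Let $\Pi=\T\times[0,1]$. The pressure of a wave is determined by $(\kappa,\eta,v)$, so we identify the wave with
\[
(\kappa,\eta,W)\in[0,\infty)\times C^{2,1/2}(\T)\times C^2(\Pi;\R^2),\qquad W(x,z)=v(x,z\eta(x)).
\]
In this topology, let $\cS$ be the set of unbroken waves and let $\cC$ be the connected component of $\cS$ that contains the state of rest. The following theorems are proved in Section~\ref{sec:synthesis}.

\begin{thm}[Continuation up to breaking]\label{thm1}
Let $\mu,c,h>0$ and $g\ge0$, and let $\mathsf f$ and $\phi$ be as in Section~\ref{sec:reform}. The following hold.
\begin{enumerate}
\item Every unbroken wave is smooth up to the boundary. For all $K,\delta>0$ the set of waves with $\kappa\le K$ and $\M\ge\delta$ is compact. On this set $\eta$ is bounded away from zero, and every $C^k$ norm of $\eta$, $v$ and $p$ is bounded.
\item Either $\cC$ contains a wave for every amplitude $\kappa\ge0$, or it contains a sequence of waves along which $\kappa$ is bounded and $\max_\Sigma v_1\to c$.
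\end{enumerate}
\end{thm}

The theorem needs no sign condition on the forcing and no restriction on the Reynolds number. Blow-up of a norm, loss of the graph property and contact with the bed are not separate alternatives. Both of the remaining behaviors can be seen in the shear flows $\eta=h$, $v=\pm\kappa\mu^{-1}(hy-y^2/2)e_1$, which correspond to $\mathsf f=\pm e_1$ and $\phi=0$. With the minus sign they are unbroken for all $\kappa$, and with the plus sign their margin vanishes at $\kappa=2\mu c/h^2$.

For waves driven by an applied pressure we obtain a conclusion with no alternatives. It is a viscous counterpart of the theorem of Constantin and Strauss \cite{CS}.

\begin{thm}[Pressure driven waves approach breaking]\label{thm2}
Let $\mu,c,h>0$, $g\ge0$, $\mathsf f=0$ and $\phi=\phi(x)\in C^\infty(\T)$. The following hold.
\begin{enumerate}
\item Suppose that $\phi$ is not constant on any interval. Then for every $s\in[0,c)$ the set $\cC$ contains a wave with $\max_\Sigma v_1=s$. In particular
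\[
\sup_{\cC}\,\max_\Sigma v_1=c.
\]
\item Suppose only that $\phi$ is not constant. Then for every $s\in[0,c)$ the set $\cC$ contains a wave with $\max_{\overline\Omega}v_1=s$.
\end{enumerate}
\end{thm}

The first item covers every nonconstant real analytic profile. Its proof is quantitative. For $\phi=\cos2\pi x$, for instance, Proposition~\ref{prop:amplitude} shows that an unbroken wave of large amplitude $\kappa$ must have $\M\le C\kappa^{-1/6}$. We do not construct a limiting wave, and we do not decide whether the surface stagnates or turns vertical in the limit. In Theorem~\ref{thm2} we do not claim that $\kappa$ stays bounded as $\M\to0$.

We now describe the proofs. As in \cite{Nguyen,NS}, the connected set comes from the Leray--Schauder degree. The compactness that it requires is supplied here by the kinematic condition $\eta'=-v_2/(c-v_1)$, which makes an unbroken surface one derivative smoother than the velocity.

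The main difficulty in Theorem~\ref{thm1} is the a priori estimate. The dissipation controls only the $H^1$ norm of $\eta$, whereas the constants in Korn's inequality and in the regularity theory of the Stokes system deteriorate with the maximal slope $L$. We therefore pass to the Airy stress function, for which the free surface is a clamped boundary. This device is classical in the study of Saint-Venant's principle \cite{Knowles,Oleinik}, and a related potential for steady Navier--Stokes flow was introduced in \cite{SHG}. Together with \eqref{odd} and Widman's hole filling argument \cite{Widman}, it shows that the strain decays near the surface with an exponent that is \emph{independent of $L$}. A logarithmic interpolation in the spirit of \cite{BG} then gives
\[
\M\,L\le C\sqrt L\,(1+\log L),
\]
which bounds $L$. Contact with the bed is excluded because the dissipation would diverge logarithmically, as in the contact line paradox of Huh and Scriven \cite{HS}.

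Theorem~\ref{thm2} needs estimates that are uniform in $\kappa$. One cannot expect the total dissipation to obey such an estimate, since a large pressure can squeeze part of the fluid into a thin film. We show that the dissipation above a fixed height is nevertheless bounded. For this we use Hopf's method of background flows \cite{Hopf}, but our background is the Stokes flow in the same domain. It is controlled by an exact weighted identity, \eqref{squares} below, which is a sum of squares precisely because the surface is a graph. The identity is related to the Rellich identities of \cite{FKV} and to the weighted positivity of the bilaplacian in \cite{MM}.

Section~\ref{sec:prelim} collects the basic estimates and the linear theory. Section~\ref{sec:analysis} contains the a priori estimates and the construction of $\cC$. Section~\ref{sec:refine} proves the estimates that are uniform in $\kappa$ and assembles the two theorems.

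\subsection{Notational conventions}

Unless we say otherwise, $C$ denotes a positive constant that depends only on $\mu,g,c,h,\mathsf f,\phi$. We write $m=\min\eta$, so that $m\le h$. Integrals over $\Sigma$ are taken with respect to $dx$. Balls, rectangles and triangles are taken in the periodic lift of $\Omega$ to the plane. We set
\[
\langle\Phi,\Psi\rangle=\re\int_\Omega\cD\Phi\,\overline{\cD\Psi},\qquad\sn\Psi=\langle\Psi,\Psi\rangle^{1/2}.
\]
For a wave $|\D v|^2=2|\cD\psi|^2$, so the dissipation is $4\mu\sn\psi^2$.

We let $\cH$ be the space of real functions $\Psi\in H^2(\Omega)$ for which there are constants $q,\gamma$ with
\[
\Psi=0\text{ on }\Sigma,\qquad\Psi=-q\text{ and }\Psi_y=\gamma\text{ on }\Sigma_0.
\]
We call $(q,\gamma)$ the \emph{data} of $\Psi$, and write $\cH_0$ for the subspace where $\gamma=0$. The stream function of a wave lies in $\cH$ and has data $(Q,c)$.

We use Korn's inequality in the following standard forms \cite{KO}. On a bounded Lipschitz domain, $\norm w_{H^1}\le C(\norm{\D w}_{L^2}+\norm w_{L^2})$, and the last term may be dropped if $w$ vanishes on a segment. On a domain that is star-shaped with respect to a ball, there is a constant skew matrix $A$ with $\norm{\nabla w-A}_{L^2}\le C\norm{\D w}_{L^2}$, where $C$ depends only on the ratio of the diameters of the domain and the ball. In particular $\cH_0$ is a Hilbert space for $\langle\cdot,\cdot\rangle$.

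\section{Preliminaries}\label{sec:prelim}

\subsection{Estimates valid under every graph}

The constants in this subsection do not depend on the shape of the surface.

\begin{lem}[Pointwise bounds]\label{lem:pointwise}
Let $\eta\in C^2(\T)$ be positive with mean $h$, and let $\Psi\in\cH$ have data $(q,\gamma)$. The following hold, with $C$ depending only on $h$.
\begin{enumerate}
\item For $y\le m$ we have $|\Psi+q-\gamma y|\le Cy\sn\Psi$. In particular $|q-\gamma m|\le Cm\sn\Psi$.
\item For $y\le h$ we have $|\Psi|\le C(y+m)(|\gamma|+\sn\Psi)$. Moreover $\norm\Psi_{L^\infty(\Omega)}\le C(|\gamma|+\sn\Psi)$.
\item We have $\int_\Sigma\Psi_x^2/\eta\le\sn\Psi^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(x,y)\in\overline\Omega$, and let $\Delta$ be the triangle with vertices $(x,y)$ and $(x\pm y,0)$. If $y\le h$ and $\Delta\subset\overline\Omega$, then d'Alembert's formula for $\Psi_{yy}-\Psi_{xx}=-2\im\cD\Psi$ gives
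\begin{equation}\label{triangle}
|\Psi(x,y)+q-\gamma y|=\Big|\int_\Delta\im\cD\Psi\Big|\le Cy\sn\Psi,
\end{equation}
because $\Delta$ has area $y^2$ and meets at most $2h+2$ periods. This applies whenever $y\le m$. Evaluating at a lowest point of $\Sigma$ completes the first item.

If $y\ge m$, let $x'$ be a point nearest to $x$ with $\eta(x')=y$. The rectangle $R$ with vertices $(x,0)$, $(x',0)$, $(x',y)$, $(x,y)$ lies in one period of $\overline\Omega$, so $|R|\le h$. Since $\Psi(x',y)=0$ and $\Psi$ is constant on the bed,
\begin{equation}\label{rectangle}
|\Psi(x,y)|=\Big|\int_R\Psi_{xy}\Big|\le|R|^{1/2}\sn\Psi.
\end{equation}
Together with the first item this gives the $L^\infty$ bound. If $\Delta\not\subset\overline\Omega$, then $y>m$ and $|x-x'|\le y$, so $|R|\le y^2$. Hence for $y\le h$ one of \eqref{triangle} and \eqref{rectangle} gives the other bound in the second item.

The third item follows from $\Psi_x(x,\eta(x))=\int_0^{\eta(x)}\Psi_{xy}\,dy$ and the Cauchy--Schwarz inequality.
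\end{proof}

\begin{lem}[Dissipation and height]\label{lem:energy}
Every wave satisfies $\sn\psi^2\le C(\kappa+\kappa^2)$ and $\norm\psi_{L^\infty}\le C(1+\kappa)$. The only wave with $\kappa=0$ is the state of rest. An unbroken wave also satisfies
\[
\sqrt{\max\eta}\le\sqrt h+\sn\psi/(2\M).
\]
\end{lem}

\begin{proof}
Take $\Psi=\psi-cy$ in \eqref{weak}, so that $\nabla^\perp\Psi=v$. Gravity does no work, as $\int_\Omega v_2=\int_\Omega\psi_x=0$. With $G=\mathsf f-\nabla\phi$ we obtain
\[
4\mu\sn\psi^2=\kappa\int_\Omega G\cdot v=\kappa\Big(c\int_\Omega G_1+\int_\Omega\psi\,(\pd_yG_1-\pd_xG_2)+\int_{\Sigma_0}\psi\,G_1\Big)\le C\kappa(1+\norm\psi_{L^\infty}).
\]
The first two bounds now follow from Lemma~\ref{lem:pointwise}. If $\kappa=0$, then $\D v=0$, so $v=0$, and the kinematic condition gives $\eta=h$.

For an unbroken wave $\M|\eta'|\le|v_2|=|\psi_x|$ on $\Sigma$. The third item of Lemma~\ref{lem:pointwise} gives $\norm{(\sqrt\eta)'}_{L^2}\le\sn\psi/(2\M)$, and $\eta$ takes the value $h$.
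\end{proof}

\subsection{The traction problem}

We record the classical regularity theory in the form that we need.

\begin{lem}[Estimates for the Stokes system]\label{lem:stokes}
The following hold.
\begin{enumerate}
\item Let $k\ge2$, $0<\eta\in C^{k,1/2}(\T)$ and $G\in C^{k-2,1/2}(\overline\Omega)$. The problem
\begin{equation}\label{stokes}
-\dv T(v,p)=G\text{ and }\dv v=0\text{ in }\Omega,\qquad v=0\text{ on }\Sigma_0,\qquad T(v,p)N=0\text{ on }\Sigma
\end{equation}
has a unique solution, and $\norm v_{C^{k,1/2}}+\norm p_{C^{k-1,1/2}}\le C\norm G_{C^{k-2,1/2}}$. The constant depends only on $k$, $\mu$ and upper bounds for $\norm\eta_{C^{k,1/2}}$ and $1/m$. After pulling back to $\Pi$, the solution operator depends continuously on $\eta$.
\item Let $L\ge1$, and let $\zeta\in C^3([-1,1])$ satisfy $\zeta(0)=0$, $|\zeta'|\le L$ and $|\zeta''|,|\zeta'''|\le1$. Put $U_s=\{|x|<s,\ -3Ls<y<\zeta(x)\}$. Suppose that $r\in[0,1]$, $b\in\R^2$, and $(w,\pi)\in C^{2,1/2}\times C^{1,1/2}$ solves
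\[
r(w+b)\cdot\nabla w-\dv T(w,\pi)=G,\qquad\dv w=0\qquad\text{in }U_1,
\]
with zero traction on the graph of $\zeta$. If $|b|+\norm w_{H^1(U_1)}+\norm G_{C^{1/2}(U_1)}\le\Lambda$, then
\[
\norm w_{C^{2,1/2}(U_{1/2})}\le C(\mu,L,\Lambda)\big(\norm w_{H^1(U_1)}+\norm G_{C^{1/2}(U_1)}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The Stokes system is elliptic in the sense of Agmon, Douglis and Nirenberg, and both boundary conditions satisfy their complementing condition. So the Schauder and $L^p$ estimates of \cite[Sections 9 and 10]{ADN} apply.

For the first item, Korn's inequality gives unique weak solvability, also when a divergence and a traction are prescribed. By elliptic regularity, $(v,p)\mapsto(\dv T,\dv v,TN|_\Sigma)$ is an isomorphism from $\{v\in C^{k,1/2}:v|_{\Sigma_0}=0\}\times C^{k-1,1/2}$ onto $C^{k-2,1/2}\times C^{k-1,1/2}\times C^{k-1,1/2}$, with the stated bound. Its pullback to $\Pi$ depends continuously on $\eta$ in the operator norm, and hence so does the inverse.

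For the second item we first bound the pressure. Extend $\pi$ by a constant to a function of mean zero on the box $(-1,1)\times(-3L,2L)$. This extension is the divergence of a field in $H^1_0$ of the box, with a bound \cite[Chapter III]{Galdi}. Testing the equation with that field bounds $\norm\pi_{L^2(U_1)}$ by the right side of the asserted estimate. Next, $w\cdot\nabla w\in L^{3/2}$. On successively smaller domains the local estimates therefore control $w$ in $W^{2,3/2}$, then in $W^{2,6}$, and then in $C^{2,1/2}$. At each step one factor of the quadratic term is bounded by a constant depending on $\Lambda$.
\end{proof}

\section{Analysis of unbroken waves}\label{sec:analysis}

\subsection{A priori estimates}\label{sec:apriori}

Throughout this subsection we consider a wave with $\kappa\le K$ and $\M\ge\delta>0$, and constants may also depend on $K$ and $\delta$. By Lemma~\ref{lem:energy},
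\begin{equation}\label{basic}
\sn\psi+\norm\psi_{L^\infty}+\max\eta\le C.
\end{equation}
We put $L=\max\{1,\norm{\eta'}_{L^\infty}\}$. The point of the first proposition is that neither $C$ nor $\alpha$ depends on $L$.

\begin{prop}[Decay of the strain at the surface]\label{prop:decay}
There are $\alpha\in(0,1/2]$ and $C$ such that for every point $P=(x_0,R)\in\Sigma$ and every $0<r\le2R$,
\[
\norm{\cD\psi}_{L^2(\Omega\cap B_r(P))}\le C\min\{1,\,L(r/R)^\alpha\}.
\]
\end{prop}

\begin{proof}
By \eqref{basic} the ball $B_{2R}(P)$ meets a bounded number of periods, so the left side is at most $C$. It remains to prove the second bound for $r\le R$.

We first remove the force. Define a symmetric tensor $S\in C^1(\overline\Omega)$ by
\[
S_{11}=0,\qquad S_{12}=-\int_y^{\eta(x)}(F_\kappa)_1\,dy',\qquad S_{22}=\int_y^{\eta(x)}\big(\pd_xS_{12}-(F_\kappa)_2\big)\,dy'.
\]
Then $\dv S=F_\kappa$, $S=0$ on $\Sigma$, and $|S|\le CL$. By \eqref{odd}, the symmetric tensor $\sigma=\widetilde T+S$ is divergence free. The lift of $\Omega$ is simply connected, so there $\sigma=\cof\nabla^2\cA$ for a function $\cA$ of class $C^3$ up to the boundary. On $\Sigma$,
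\[
0=\sigma N=\frac d{dx}\big(\nabla^\perp\cA(x,\eta(x))\big).
\]
After subtracting an affine function we thus have $\cA=0$ and $\nabla\cA=0$ on $\Sigma$. Extended by zero above $\Sigma$, the function $\cA$ belongs to $H^2(B_R(P))$. From \eqref{sharp} and \eqref{odd},
\begin{equation}\label{airy}
i\cD\psi=\frac{\cD\cA-iS^\sharp}{2\mu-i\psi}\quad\text{in }\Omega.
\end{equation}
By \eqref{basic}, the coefficient $(2\mu-i\psi)^{-1}$ is bounded and its real part is at least $1/C$.

Let $2r\le R$ and $E_r=B_{2r}(P)\setminus\overline{B_r(P)}$. Whatever the shape of $\Sigma$, both $\cA$ and $\nabla\cA$ vanish on the vertical segment of $E_r$ above $P$. Korn's inequality for $\nabla^\perp\cA$ on a fixed annulus, Poincar\'e's inequality and scaling give, with an absolute constant,
\begin{equation}\label{annulus}
r^{-2}\norm\cA_{L^2(E_r)}+r^{-1}\norm{\nabla\cA}_{L^2(E_r)}\le C\norm{\cD\cA}_{L^2(E_r)}.
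\end{equation}
Let $\Phi$ be the product of $\cA$ with a standard cutoff that equals one on $B_r(P)$ and is supported in $B_{2r}(P)$. The field $\nabla^\perp\Phi$ vanishes on the boundary of $\Omega\cap B_{2r}(P)$, and $\cof\nabla^2\psi$ is divergence free. So by \eqref{sharp},
\[
\re\int_{\Omega\cap B_{2r}(P)}i\cD\psi\,\overline{\cD\Phi}=0.
\]
We insert \eqref{airy}. On $B_r(P)$ we have $\cD\Phi=\cD\cA$, and \eqref{annulus} gives $\norm{\cD\Phi}_{L^2(E_r)}\le C\norm{\cD\cA}_{L^2(E_r)}$. With $e(r)=\int_{B_r(P)}|\cD\cA|^2$, Young's inequality yields
\[
e(r)\le C_1\big(e(2r)-e(r)\big)+C_1L^2r^2
\]
for some $C_1\ge1$. Hence $e(r)\le\vartheta e(2r)+L^2r^2$, where $\vartheta=C_1/(C_1+1)\in[1/2,1)$. Iterating,
\[
e(2^{-j}R)\le\vartheta^j\big(e(R)+L^2R^2\big)\le CL^2\vartheta^j,
\]
where we used \eqref{airy} and \eqref{basic} to bound $e(R)$. Define $\alpha$ by $\vartheta=2^{-2\alpha}$. Then $e(r)\le CL^2(r/R)^{2\alpha}$ for all $r\le R$, and \eqref{airy} transfers this bound to $\cD\psi$.
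\end{proof}

\begin{prop}[Bound on the slope]\label{prop:slope}
We have $L\le C$.
\end{prop}

\begin{proof}
Let $P=(x_0,R)\in\Sigma$. For $|s|\le1/L$ put $a_s=(s,-1)$. The segment $\{P+ta_s:0\le t\le R\}$ lies in $\overline\Omega$ and ends on the bed, where $v=0$. Along it $\frac d{dt}(v\cdot a_s)=a_s\cdot(\D v)a_s$, and therefore
\[
|sv_1(P)-v_2(P)|\le2\int_0^R|\cD\psi(P+ta_s)|\,dt.
\]
We average over $s\in[-1/L,1/L]$, which cancels the term with $v_1$. The segments sweep out a cone $\Gamma$ with area element $t\,dt\,ds$, so
\[
|v_2(P)|\le L\int_\Gamma\frac{|\cD\psi|}t.
\]
For $j\ge0$ let $\Gamma_j$ be the part of $\Gamma$ where $2^{-j-1}R<t\le2^{-j}R$. Then $\int_{\Gamma_j}t^{-2}=(2\log2)/L$ and $\Gamma_j\subset B_{2^{1-j}R}(P)$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop:decay},
\[
\delta|\eta'(x_0)|\le|v_2(P)|\le C\sqrt L\sum_{j\ge0}\min\{1,L2^{-j\alpha}\}\le C\sqrt L\,(1+\log L).
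\]
Taking the supremum over $x_0$ proves the claim.
\end{proof}

From now on $L\ge1$ denotes the uniform bound for the slope given by Proposition~\ref{prop:slope}.

\begin{prop}[Separation from the bed]\label{prop:bed}
We have $m\ge1/C$.
\end{prop}

\begin{proof}
We may assume $m\le\min\{h,1\}$. Let $n$ be the largest integer with $4^nm\le\min\{h,1\}$. For $0\le j\le n$ choose $x_j$ with $\eta(x_j)=\eta_j:=4^jm$. Let $\Delta_j\subset\overline\Omega$ be the triangle with vertices $(x_j,\eta_j)$ and $(x_j\pm\eta_j/(2L),0)$. For $j<k$,
\[
\operatorname{dist}_\T(x_j,x_k)\ge(\eta_k-\eta_j)/L\ge(\eta_j+\eta_k)/(2L),
\]
so the triangles have disjoint interiors in $\Omega$.

The triangles are similar to one another, and $v$ vanishes on their bases. Korn's inequality, the trace inequality on the axis of symmetry, and scaling give
\[
|c\eta_j-Q|=\Big|\int_0^{\eta_j}v_1(x_j,y)\,dy\Big|\le C\eta_j\norm{\cD\psi}_{L^2(\Delta_j)}.
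\]
Hence $\sum_j|c-Q/\eta_j|^2\le C\sn\psi^2\le C$. At most one of the numbers $Q/\eta_j$ lies in $[c/2,3c/2]$. So $nc^2/4\le C$, which bounds $m$ from below.
\end{proof}

\begin{prop}[Higher regularity]\label{prop:smooth}
The wave is smooth up to the boundary, and for every $k$ the $C^k$ norms of $\eta$, $v$ and $p$ are at most $C_k$.
\end{prop}

\begin{proof}
The kinematic condition shows that $\eta\in C^{3,1/2}$. By the last two propositions and Korn's inequality, $\norm v_{H^1(\Omega)}\le C$. Fix $r_0\in(0,1/2)$, depending only on the constants above, such that $4Lr_0\le m$. For $P=(x_0,\eta(x_0))$ and $r\le r_0$ let
\[
D_r=\{|x-x_0|<r,\ \eta(x_0)-3Lr<y<\eta(x)\}\subset\Omega\cap B_{4Lr}(P).
\]
This set is star-shaped with respect to the ball of radius $r/4$ centered at $P-\frac52Lre_2$. By Korn's inequality and Proposition~\ref{prop:decay}, there are skew matrices $A_r$ with $\norm{\nabla v-A_r}_{L^2(D_r)}\le Cr^\alpha$. Then $|A_r-A_{r/2}|\le Cr^{\alpha-1}$, and $|A_r|\le C$ for $r\in[r_0/2,r_0]$. Summing over dyadic scales gives $|A_r|\le Cr^{\alpha-1}$. Let $\bar v_r$ be the mean of $v$ over $D_r$. Using Poincar\'e's inequality and a second dyadic summation, we find
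\begin{equation}\label{morrey}
\norm{\nabla v}_{L^2(D_r)}\le Cr^\alpha,\qquad|\bar v_r|\le C\qquad\text{for }0<r\le r_0.
\end{equation}

Now choose the particular radius
\[
r=\min\big\{r_0,\ \norm{\eta''}_{L^\infty}^{-1},\ \norm{\eta'''}_{L^\infty}^{-1/2}\big\},
\]
and rescale by setting
\[
\zeta(x)=\frac{\eta(x_0+rx)-\eta(x_0)}r,\qquad w=v(P+r\,\cdot)-\bar v_r,\qquad\pi=rp(P+r\,\cdot).
\]
These satisfy the hypotheses of the second item of Lemma~\ref{lem:stokes}, with $b=\bar v_r-ce_1$ and $G=r^2F_\kappa(P+r\,\cdot)$. By \eqref{morrey} we get $\norm w_{C^2(U_{1/2})}\le Cr^\alpha$. The kinematic condition reads
\[
\zeta'(x)=\frac{b_2+w_2(x,\zeta(x))}{b_1+w_1(x,\zeta(x))},
\]
and the denominator is at most $-\delta$. Differentiating twice at $x=0$ gives
\[
r|\eta''(x_0)|+r^2|\eta'''(x_0)|\le Cr^\alpha.
\]
If $r<r_0$, the supremum of the left side over $x_0$ is at least one. So in all cases $r\ge1/C$, which means that $\norm\eta_{C^3}\le C$.

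We can now apply the first item of Lemma~\ref{lem:stokes} with uniform constants. Since $H^1$ embeds in $B^0_{\infty,\infty}$ in two dimensions, interpolation gives
\[
\norm v_{C^{2,1/2}}\le C+C(1+\norm v_{C^{1/2}})\norm v_{C^{1,1/2}}\le C+C\norm v_{C^{2,1/2}}^{4/5}.
\]
Hence $\norm v_{C^{2,1/2}}\le C$. Finally, suppose that $\eta$ and $v$ are bounded in $C^{k,1/2}$ for some $k\ge2$. The kinematic condition bounds $\eta$ in $C^{k+1,1/2}$, and then Lemma~\ref{lem:stokes} bounds $v$ in $C^{k+1,1/2}$ and $p$ in $C^{k,1/2}$. The result follows by induction.
\end{proof}

By Propositions~\ref{prop:bed} and~\ref{prop:smooth} and the Arzel\`a--Ascoli theorem,
\begin{equation}\label{compact}
\text{the set of waves with }\kappa\le K\text{ and }\M\ge\delta\text{ is compact.}
\end{equation}

\subsection{Construction of the connected set}

Let $X$ be the affine space of pairs $(\eta,W)\in C^{2,1/2}(\T)\times C^2(\Pi;\R^2)$ with $\int_\T\eta=h$. Let $\cO\subset X$ be the open set where $\eta>0$ and $W_1(\cdot,1)<c$. Given $\kappa\ge0$ and $(\eta,W)\in\cO$, put $v(x,y)=W(x,y/\eta(x))$. We define
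\[
\cK(\kappa,\eta,W)=(\widetilde\eta,\widetilde W)
\]
as follows. The function $\widetilde W$ is the pullback to $\Pi$ of the velocity that solves \eqref{stokes} with $G=F_\kappa-(v-ce_1)\cdot\nabla v$. The function $\widetilde\eta$ has mean $h$ and satisfies
\[
\widetilde\eta\,'=-\beta+\int_\T\beta,\qquad\text{where }\beta=\frac{W_2(\cdot,1)}{c-W_1(\cdot,1)}.
\]

\begin{lem}[Fixed point formulation]\label{lem:fixed}
The map $\cK:[0,\infty)\times\cO\to X$ is continuous. It is compact on every bounded set on which $\eta$ and $c-W_1(\cdot,1)$ are bounded away from zero. The solutions of $\cK(\kappa,\eta,W)=(\eta,W)$ are exactly the unbroken waves. For $\kappa=0$, the state of rest has fixed point index one.
\end{lem}

\begin{proof}
Continuity follows from Lemma~\ref{lem:stokes}. On a set of the stated kind, $(\widetilde\eta,\widetilde W)$ is bounded in $C^3\times C^{2,1/2}$, which gives compactness.

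An unbroken wave is clearly a fixed point. Conversely, at a fixed point $v\in C^{2,1/2}$, and all of \eqref{TW} holds except that the kinematic condition is replaced by
\[
c\eta'+v\cdot N=(c-v_1)\int_\T\beta\quad\text{on }\Sigma.
\]
The left side has integral zero, because $\dv v=0$ and $v=0$ on the bed. Since $c-v_1>0$ on $\Sigma$, it follows that $\int_\T\beta=0$.

For $\kappa=0$ consider the homotopy $(\widetilde\eta,t\widetilde W)$ with $t\in[0,1]$. As above, a fixed point solves \eqref{TW} with $\kappa=0$, except that the convective term and gravity are multiplied by $t$. Neither does any work, so pairing with $v$ gives $\D v=0$. Hence $(h,0)$ is the only fixed point for every $t$. The same holds for the further homotopy $(h+t(\widetilde\eta-h),0)$, which ends at a constant map. So the index is one.
\end{proof}

\begin{prop}[A global connected set]\label{prop:global}
The function $\kappa+1/\M$ is unbounded on $\cC$.
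\end{prop}

\begin{proof}
We follow the classical argument of \cite{LS,Rabinowitz}. Suppose that the function is bounded. By \eqref{compact}, the space $\cS$ is locally compact and its component $\cC$ is compact. So $\cC$ is contained in a set $\cC'\subset\cS$ that is both compact and open in $\cS$.

Let $\mathcal V$ be the $\ep$-neighborhood of $\cC'$ in $[0,\infty)\times X$. For small $\ep$ the closure of $\mathcal V$ lies in $[0,\infty)\times\cO$, the map $\cK$ is compact on it, and it contains no fixed points other than those of $\cC'$. Let $\mathcal V_\kappa$ be the slice of $\mathcal V$ at $\kappa$. By homotopy invariance, the Leray--Schauder degree of $I-\cK(\kappa,\cdot)$ on $\mathcal V_\kappa$ does not depend on $\kappa$. By Lemmas~\ref{lem:energy} and~\ref{lem:fixed} it equals one for $\kappa=0$. For large $\kappa$ the slice is empty, and the degree is zero. This is a contradiction.
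\end{proof}

\section{Further refinements for pressure driven waves}\label{sec:refine}

In the next two subsections $\mathsf f=0$ and $\phi=\phi(x)$. Constants depend neither on $\kappa$ nor on the margin. We fix a smooth function $\theta:[0,\infty)\to[0,1]$ with $\theta=1$ on $[0,1/2]$ and $\theta=0$ on $[1,\infty)$.

\subsection{Stokes flow under a graph}

In this subsection $\eta\in C^2(\T)$ is any positive function with mean $h$.

\begin{lem}[A weighted identity]\label{lem:identity}
Let $\Psi\in\cH$ have data $(q,\gamma)$, and let $\chi$ be a smooth function of $y$. Then
\begin{multline*}
2\langle\Psi,\chi\Psi\rangle=2\int_\Omega\chi|\cD\Psi|^2+\frac12\int_\Sigma\chi'|\nabla\Psi|^2-\int_\Omega\Big(\chi''|\nabla\Psi|^2+\frac12\chi'''\Psi\Psi_y\Big)\\
-\frac12\gamma^2\chi'(0)+\frac12q\gamma\chi''(0).
\end{multline*}
\end{lem}

\begin{proof}
We have $\cD(\chi\Psi)=\chi\cD\Psi+\chi'(\Psi_x-i\Psi_y)-\frac i2\chi''\Psi$. A direct computation then gives
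\[
2\re\big(\cD\Psi\,\overline{\cD(\chi\Psi)}\big)=2\chi|\cD\Psi|^2+\chi'\dv Y-\tfrac12\chi''\Psi(\Psi_{xx}-\Psi_{yy}),
\]
where $Y=(-\Psi_x\Psi_y,\ \frac32\Psi_x^2+\frac12\Psi_y^2)\in W^{1,1}$. On $\Sigma$ we have $\Psi_x=-\eta'\Psi_y$, so $Y\cdot N=\frac12|\nabla\Psi|^2$. On the bed $Y_2=\frac12\gamma^2$. Integrating by parts,
\begin{align*}
\int_\Omega\chi'\dv Y&=\frac12\int_\Sigma\chi'|\nabla\Psi|^2-\frac12\gamma^2\chi'(0)-\int_\Omega\chi''\Big(\frac32\Psi_x^2+\frac12\Psi_y^2\Big),\\
-\frac12\int_\Omega\chi''\Psi(\Psi_{xx}-\Psi_{yy})&=\frac12\int_\Omega\chi''(\Psi_x^2-\Psi_y^2)-\frac12\int_\Omega\chi'''\Psi\Psi_y+\frac12q\gamma\chi''(0).
\end{align*}
Adding these proves the identity.
\end{proof}

Let $\Psi^S$ minimize $\sn\cdot$ among the members of $\cH$ with $\gamma=c$, and denote its data by $(q,c)$. Thus
\begin{equation}\label{orth}
\langle\Psi^S,\Psi\rangle=0\qquad\text{for all }\Psi\in\cH_0.
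\end{equation}
This is the Stokes flow that is driven by the moving bed and slips freely along $\Sigma$.

\begin{prop}[Uniform estimates for the Stokes flow]\label{prop:background}
The following hold, with $C$ depending only on $c$ and $h$.
\begin{enumerate}
\item $0<q\le C\sqrt m$.
\item $\int_\Omega(y+q+m)|\cD\Psi^S|^2\le C$.
\item $\int_{\Omega\cap\{y<t\}}\big(|\nabla\Psi^S|^2+t^{-2}|\Psi^S|^2\big)\le Ct$ for every $t\ge q$.
\item $|\Psi^S|^2\le C(y+q)$ for $y\le h$.
\end{enumerate}
\end{prop}

\begin{proof}
Comparison with $cy\,\theta(y/m)$ gives $\sn{\Psi^S}^2\le C/m$. The first item of Lemma~\ref{lem:pointwise} then gives $|q|\le C\sqrt m$.

To find the sign of $q$, let $\Phi$ minimize $\sn\cdot$ among the members of $\cH$ with data $(1,0)$. Then $\Phi$ is orthogonal to every function with data $(0,0)$. The function $y\Phi$ has data $(0,-1)$, so $\Psi^S+cy\Phi-q\Phi$ has data $(0,0)$. Also $\langle\Phi,\Psi^S\rangle=0$ by \eqref{orth}. Using Lemma~\ref{lem:identity} with $\chi=y$, we obtain
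\[
q\sn\Phi^2=c\langle\Phi,y\Phi\rangle=c\int_\Omega y|\cD\Phi|^2+\frac c4\int_\Sigma|\nabla\Phi|^2>0.
\]
This proves the first item.

If $\chi(0)=q/c$ and $\chi'(0)=1$, then $\chi\Psi^S\in\cH_0$, and so $\langle\Psi^S,\chi\Psi^S\rangle=0$. With $\chi=y+q/c$, Lemma~\ref{lem:identity} gives
\[
2\int_\Omega(y+q/c)|\cD\Psi^S|^2+\frac12\int_\Sigma|\nabla\Psi^S|^2=\frac{c^2}2.
\]
Together with $m\sn{\Psi^S}^2\le C$, this proves the second item.

Next take $\chi=q/c+t(1-e^{-y/t})$, which is positive. For any $\Psi$,
\[
e^{-y/t}\Big(\Psi_y^2-\frac{\Psi\Psi_y}{2t}\Big)=e^{-y/t}\Big(\Psi_y-\frac\Psi{2t}\Big)^2+\frac1{4t}\pd_y\big(e^{-y/t}\Psi^2\big).
\]
So Lemma~\ref{lem:identity} becomes
\begin{multline}\label{squares}
2\int_\Omega\chi|\cD\Psi^S|^2+\frac12\int_\Sigma e^{-y/t}|\nabla\Psi^S|^2+\frac1t\int_\Omega e^{-y/t}\Big((\Psi^S_x)^2+\Big(\Psi^S_y-\frac{\Psi^S}{2t}\Big)^2\Big)\\
=\frac{c^2}2+\frac{qc}{2t}+\frac{q^2}{4t^2}.
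\end{multline}
For $t\ge q$ the right side is at most $C$. Applying \eqref{squares} with $t$ and with $2t$, we control $\Psi^S_x$, $\Psi^S_y-\Psi^S/(2t)$ and $\Psi^S_y-\Psi^S/(4t)$ on $\{y<t\}$. This gives the third item.

For the last item fix $y\le h$, and let $t=y+q\le C$ and $I=\{x:\eta(x)>y\}$. We integrate upward from the bed, where $\Psi^S=-q$ and $\Psi^S_x=0$. By the second and third items,
\begin{align*}
\int_I|\Psi^S(x,y)|^2\,dx&\le2q^2+2y\int_I\int_0^y|\Psi^S_y|^2\,dy'\,dx\le Ct^2,\\
t\int_I|\Psi^S_x(x,y)|^2\,dx&=\int_I\int_0^y\Big(|\Psi^S_x|^2+2(y'+q)\Psi^S_x\Psi^S_{xy}\Big)\,dy'\,dx\le Ct.
\end{align*}
Extended by zero outside $I$, the function $f=\Psi^S(\cdot,y)$ belongs to $H^1(\T)$. Hence
\[
\sup|f|^2\le\norm f_{L^2}^2+2\norm f_{L^2}\norm{f'}_{L^2}\le Ct.\qedhere
\]
\end{proof}

\subsection{Estimates that are uniform in the amplitude}

We return to waves, which need not be unbroken unless we say so. The force $F_\kappa=-\nabla(\kappa\phi+gy)$ is a gradient, so the right side of \eqref{weak} vanishes for $\Psi\in\cH_0$. Let $\psi^B\in\cH$ be any \emph{background}, that is, any function with $\gamma=c$. Then $\psi^R=\psi-\psi^B$ belongs to $\cH_0$. Testing \eqref{weak} with $\psi^R$ gives
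\begin{equation}\label{split}
2\mu\sn{\psi^R}^2=-2\mu\langle\psi^B,\psi^R\rangle+\re\int_\Omega i\psi\,\cD\psi^B\,\overline{\cD\psi^R}.
\end{equation}

\begin{lem}[The flat background]\label{lem:flat}
There is $\ep_0\in(0,h/4]$ with the following property. If $0<\ep\le\min\{m,\ep_0\}$ and $\psi^B=cy\,\theta(y/\ep)$, then $\sn{\psi^R}^2+\sn\psi^2\le C/\ep$. In particular, every wave satisfies
\[
\sn\psi^2\le C/m,\qquad|Q|\le C\sqrt m.
\]
\end{lem}

\begin{proof}
We have $\sn{\psi^B}^2\le C/\ep$. The function $i\cD\psi^B$ is real, depends only on $y$, and is supported in $\{y\le m\}$. There $\psi^R_{xy}$ has mean zero in $x$. So we may replace $\psi$ by $\psi+Q$ in the last term of \eqref{split}. By Lemma~\ref{lem:pointwise}, $|\psi+Q|\le C\ep(1+\sn\psi)$ for $y\le\ep$. Thus
\[
\sn{\psi^R}\le C\ep^{-1/2}+C\ep^{1/2}(1+\sn\psi),
\]
and for small $\ep_0$ the last term can be absorbed. The final bounds follow by taking $\ep=\min\{m,\ep_0\}$ and using Lemma~\ref{lem:pointwise} once more.
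\end{proof}

\begin{prop}[The flow away from the bed]\label{prop:away}
For every wave there is $\psi^R\in\cH_0$ such that $\psi^R=\psi$ for $y\ge h/4$ and
\[
\sn{\psi^R}+\norm{\psi^R}_{L^\infty}\le C.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:pointwise} it is enough to bound $\sn{\psi^R}$. Let $\ep\le\ep_0$ be a small number, to be fixed below. By Proposition~\ref{prop:background} there is $m_1\in(0,\ep]$, depending only on $\ep$, $c$ and $h$, such that $m\le m_1$ implies $q\le\ep$. If $m>m_1$, we use Lemma~\ref{lem:flat} with $m_1$ in place of $\ep$.

Suppose that $m\le m_1$, and take $\psi^B=\theta(y/\ep)\Psi^S$. The constants below do not depend on $\ep$. The difference $\cD\psi^B-\theta(y/\ep)\cD\Psi^S$ is supported in $\{\ep/2\le y\le\ep\}$. By the third item of Proposition~\ref{prop:background} with $t=\ep$, its squared $L^2$ norm is at most $C/\ep$. Together with the second item, this gives
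\begin{equation}\label{cut}
\sn{\Psi^S-\psi^B}^2\le C/\ep,\qquad\int_\Omega(y+q+m)|\cD\psi^B|^2\le C.
\end{equation}
By \eqref{orth},
\[
|\langle\psi^B,\psi^R\rangle|=|\langle\psi^B-\Psi^S,\psi^R\rangle|\le C\ep^{-1/2}\sn{\psi^R}.
\]
For $y\le\ep$, the fourth item of Proposition~\ref{prop:background} and the second item of Lemma~\ref{lem:pointwise} give
\[
|\psi|\le|\psi^B|+|\psi^R|\le C\sqrt{y+q}+C(y+m)\sn{\psi^R}\le C\sqrt{y+q+m}\,\big(1+\sqrt\ep\,\sn{\psi^R}\big).
\]
So by \eqref{cut} we have $\norm{\psi\,\cD\psi^B}_{L^2}\le C(1+\sqrt\ep\,\sn{\psi^R})$. Inserting these bounds in \eqref{split}, we get
\[
\sn{\psi^R}\le C\ep^{-1/2}+C\sqrt\ep\,\sn{\psi^R}.
\]
We now fix $\ep$ so small that the last term can be absorbed.
\end{proof}

\begin{prop}[Bounds on the amplitude]\label{prop:amplitude}
The following hold.
\begin{enumerate}
\item For every unbroken wave there is an interval $J\subset\T$ with
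\[
|J|\ge\min\{1,\M^2/C\},\qquad\kappa\int_J|\phi'|^2\le C.
\]
\item For every $\delta>0$ there is $C_\delta$ such that each wave with $v_1\le c-\delta$ in $\overline\Omega$ satisfies $\kappa\int_\T|\phi'|^2\le C_\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $0<t\le h$, and let $\Theta$ be a smooth nondecreasing function of $y$ that vanishes for $y\le t/2$ and equals one for $y\ge t$. For $\Psi=\phi'(x)\Theta(y)$ we have
\[
\int_\Omega F_\kappa\cdot\nabla^\perp\Psi=\kappa\int_\T|\phi'|^2\,\Theta(\eta)-g\int_\Omega\phi''\Theta.
\]
Since $\Omega$ has area $h$, we also have $\sn\Psi\le C_t$. So \eqref{weak} gives
\begin{equation}\label{force}
\kappa\int_{\{\eta\ge t\}}|\phi'|^2\le C+C_t\big(1+\norm\psi_{L^\infty(y>t/2)}\big)\norm{\cD\psi}_{L^2(y>t/2)}.
\end{equation}

For the first item take $t=h/2$. By Proposition~\ref{prop:away}, the right side of \eqref{force} is at most $C$. Let $J$ be a component of $\{\eta>h/2\}$ that contains a point where $\eta=h$. On the part of $\Sigma$ above $J$ we have $\M|\eta'|\le|\psi_x|=|\psi^R_x|$. The third item of Lemma~\ref{lem:pointwise} therefore gives
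\[
\int_J|(\sqrt\eta)'|^2\le\frac{\sn{\psi^R}^2}{4\M^2}\le\frac C{\M^2}.
\]
Either $J=\T$, or $\sqrt\eta$ varies on $J$ by at least $\sqrt h-\sqrt{h/2}$. In the latter case the Cauchy--Schwarz inequality gives $|J|\ge\M^2/C$.

For the second item, computing the flux at a point where $\eta=h$ gives $Q\ge\delta h$. By Lemma~\ref{lem:flat} we have $m\ge t:=\delta^2/C$. Lemmas~\ref{lem:flat} and~\ref{lem:pointwise} then give $\sn\psi+\norm\psi_{L^\infty}\le C_\delta$. Now apply \eqref{force} with this value of $t$.
\end{proof}

\subsection{Synthesis}\label{sec:synthesis}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The first item consists of Propositions~\ref{prop:bed} and~\ref{prop:smooth} and of \eqref{compact}. For the second item, suppose first that $\kappa$ is unbounded on $\cC$. Since $\cC$ is connected and contains the state of rest, $\kappa$ then takes every value in $[0,\infty)$. Otherwise, Proposition~\ref{prop:global} gives a sequence in $\cC$ along which $\kappa$ is bounded and $\M\to0$.
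\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that $\phi$ is not constant on any interval. By compactness of $\T$, for each $\ell\in(0,1]$ the integrals $\int_J|\phi'|^2$ over intervals of length at least $\ell$ have a positive lower bound. If $\M$ were bounded away from zero on $\cC$, the first item of Proposition~\ref{prop:amplitude} would therefore bound $\kappa$ on $\cC$. This contradicts Proposition~\ref{prop:global}. Hence the continuous function $\max_\Sigma v_1$ has supremum $c$ on the connected set $\cC$. It vanishes at the state of rest, so it takes every value in $[0,c)$.

Now suppose only that $\phi$ is not constant. If $\max_{\overline\Omega}v_1\le c-\delta$ on all of $\cC$ for some $\delta>0$, then $\M\ge\delta$ on $\cC$, and the second item of Proposition~\ref{prop:amplitude} bounds $\kappa$. This again contradicts Proposition~\ref{prop:global}. So $\max_{\overline\Omega}v_1$ has supremum at least $c$ on $\cC$, and we conclude by connectedness as before.
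\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} F.~Abergel and J.-H.~Bailly. Stationary free surface viscous flows without surface tension in three dimensions. \emph{Differential Integral Equations}, 25:801--820, 2012.

\bibitem{AW} D.~Abraham and M.~H.~Wheeler. Global bifurcation for steady viscous roll waves on an incline. Preprint, arXiv:2607.21142, 2026.

\bibitem{ADN} S.~Agmon, A.~Douglis, and L.~Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions. II. \emph{Comm. Pure Appl. Math.}, 17:35--92, 1964.

\bibitem{AFT} C.~J.~Amick, L.~E.~Fraenkel, and J.~F.~Toland. On the Stokes conjecture for the wave of extreme form. \emph{Acta Math.}, 148:193--214, 1982.

\bibitem{Avron} J.~E.~Avron. Odd viscosity. \emph{J. Statist. Phys.}, 92:543--557, 1998.

\bibitem{BaN} S.~A.~Banihashemi and H.~Q.~Nguyen. On large periodic traveling wave solutions to the free boundary Stokes and Navier--Stokes equations. Preprint, arXiv:2601.14085, 2026.

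\bibitem{Bemelmans} J.~Bemelmans. On a free boundary problem for the stationary Navier--Stokes equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 4:517--547, 1987.

\bibitem{BG} H.~Brezis and T.~Gallou\"et. Nonlinear Schr\"odinger evolution equations. \emph{Nonlinear Anal.}, 4:677--681, 1980.

\bibitem{BrN} J.~Brownfield and H.~Q.~Nguyen. Slowly traveling gravity waves for Darcy flow: existence and stability of large waves. \emph{Comm. Math. Phys.}, 405:Paper No.~222, 2024.

\bibitem{CS} A.~Constantin and W.~Strauss. Exact steady periodic water waves with vorticity. \emph{Comm. Pure Appl. Math.}, 57:481--527, 2004.

\bibitem{FKV} E.~B.~Fabes, C.~E.~Kenig, and G.~C.~Verchota. The Dirichlet problem for the Stokes system on Lipschitz domains. \emph{Duke Math. J.}, 57:769--793, 1988.

\bibitem{Galdi} G.~P.~Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations. Steady-State Problems}. Springer, second edition, 2011.

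\bibitem{survey} S.~V.~Haziot, V.~M.~Hur, W.~A.~Strauss, J.~F.~Toland, E.~Wahl\'en, S.~Walsh, and M.~H.~Wheeler. Traveling water waves---the ebb and flow of two centuries. \emph{Quart. Appl. Math.}, 80:317--401, 2022.

\bibitem{Hopf} E.~Hopf. Ein allgemeiner Endlichkeitssatz der Hydrodynamik. \emph{Math. Ann.}, 117:764--775, 1941.

\bibitem{HS} C.~Huh and L.~E.~Scriven. Hydrodynamic model of steady movement of a solid/liquid/fluid contact line. \emph{J. Colloid Interface Sci.}, 35:85--101, 1971.

\bibitem{Knowles} J.~K.~Knowles. On Saint-Venant's principle in the two-dimensional linear theory of elasticity. \emph{Arch. Rational Mech. Anal.}, 21:1--22, 1966.

\bibitem{KT} J.~Koganemaru and I.~Tice. Traveling wave solutions to the inclined or periodic free boundary incompressible Navier--Stokes equations. \emph{J. Funct. Anal.}, 285:Paper No.~110057, 2023.

\bibitem{KO} V.~A.~Kondratiev and O.~A.~Oleinik. Boundary-value problems for the system of elasticity theory in unbounded domains. Korn's inequalities. \emph{Russian Math. Surveys}, 43(5):65--119, 1988.

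\bibitem{LT} G.~Leoni and I.~Tice. Traveling wave solutions to the free boundary incompressible Navier--Stokes equations. \emph{Comm. Pure Appl. Math.}, 76:2474--2576, 2023.

\bibitem{LS} J.~Leray and J.~Schauder. Topologie et \'equations fonctionnelles. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 51:45--78, 1934.

\bibitem{MM} S.~Mayboroda and V.~Maz'ya. Boundedness of the gradient of a solution and Wiener test of order one for the biharmonic equation. \emph{Invent. Math.}, 175:287--334, 2009.

\bibitem{Nguyen} H.~Q.~Nguyen. Large traveling capillary-gravity waves for Darcy flow. Preprint, arXiv:2311.01299, 2023.

\bibitem{NS} H.~Q.~Nguyen and N.~Stevenson. On large periodic traveling surface waves in porous media. Preprint, arXiv:2601.11800, 2026.

\bibitem{NT} H.~Q.~Nguyen and I.~Tice. Traveling wave solutions to the one-phase Muskat problem: existence and stability. \emph{Arch. Ration. Mech. Anal.}, 248:Paper No.~5, 2024.

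\bibitem{Oleinik} O.~A.~Oleinik. Energetic estimates analogous to the Saint-Venant principle and their applications. In \emph{Equadiff IV}, Lecture Notes in Math. 703, pages 328--339. Springer, 1979.

\bibitem{Rabinowitz} P.~H.~Rabinowitz. Some global results for nonlinear eigenvalue problems. \emph{J. Funct. Anal.}, 7:487--513, 1971.

\bibitem{SHG} M.~Scholle, A.~Haas, and P.~H.~Gaskell. A first integral of Navier--Stokes equations and its applications. \emph{Proc. R. Soc. A}, 467:127--143, 2011.

\bibitem{STmulti} N.~Stevenson and I.~Tice. Traveling wave solutions to the multilayer free boundary incompressible Navier--Stokes equations. \emph{SIAM J. Math. Anal.}, 53:6370--6423, 2021.

\bibitem{STslow} N.~Stevenson and I.~Tice. Well-posedness of the stationary and slowly traveling wave problems for the free boundary incompressible Navier--Stokes equations. \emph{J. Funct. Anal.}, 287:Paper No.~110617, 2024.

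\bibitem{STbore} N.~Stevenson and I.~Tice. Gravity driven traveling bore wave solutions to the free boundary incompressible Navier--Stokes equations. Preprint, arXiv:2505.24562, 2025.

\bibitem{STshallow} N.~Stevenson and I.~Tice. Stationary wave solutions to two dimensional viscous shallow water equations: theory of small and large solutions. Preprint, arXiv:2502.11899, 2025.

\bibitem{Toland} J.~F.~Toland. On the existence of a wave of greatest height and Stokes's conjecture. \emph{Proc. Roy. Soc. London Ser. A}, 363:469--485, 1978.

\bibitem{Widman} K.-O.~Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.}, 5:299--308, 1971.

\end{thebibliography}

\end{document}
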